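# Optimal approximation and constrained minimization of monotone submodular functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm that approximates any monotone submodular function on $n$ elements, on all sets at once, within a factor $O(\sqrt{n/\log n})$. This improves the $O(\sqrt n\log n)$ bound of Goemans, Harvey, Iwata and Mirrokni and matches the lower bound of Svitkina and Fleischer. The approximation is a minimum of polynomially many modular upper bounds. It therefore gives the same factor for minimization over any family that admits linear optimization. We also determine, up to constant factors, the best randomized ratio for that problem as a joint function of $n$, the curvature, the size of the optimum, and the query budget.

## 1. Introduction

Throughout, $V$ has $n\ge4$ elements, and $f:2^V\to\mathbb Q_{\ge0}$ is monotone and submodular with $f(\emptyset)=0$. It is given by a value oracle. Running times count oracle calls and suppress polynomial factors in the encoding length of the input numbers.

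Write $f(S\mid A)=f(S\cup A)-f(A)$. This quantity is nonincreasing in $A$. The *curvature* of $f\not\equiv0$ is
$$\kappa=1-\min_{i:\,f(i)>0}\frac{f(i\mid V\setminus i)}{f(i)} .$$

We study two problems.

* **Constrained minimization.** Minimize $f$ over a family $\mathcal C$ of nonempty sets, given a $\beta$-approximate oracle for minimizing nonnegative linear functions over $\mathcal C$. We write $X^*$ for an optimum.
* **Approximation everywhere.** Construct an explicit function $\hat f$ with $f(S)\le\hat f(S)\le\alpha f(S)$ for all $S\subseteq V$.

Define
$$\Gamma(\alpha,\kappa)=\frac{\alpha}{1+(\alpha-1)(1-\kappa)}=\Big(\frac\kappa\alpha+1-\kappa\Big)^{-1}.$$

### 1.1 Previous results

Iyer, Jegelka and Bilmes [1, §5.2] proved that their supergradient algorithm MMin-I achieves ratio $\Gamma(|X^*|,\kappa)$ for $\beta=1$, and $\beta/(1-\kappa)$ in general. This is the theorem we improve.

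The best bounds we know of for general functions and constraints are the following.

* Goemans, Harvey, Iwata and Mirrokni [2] approximate $f$ everywhere within $O(\sqrt n\log n)$, and within $\sqrt{n+1}$ if $f$ is a matroid rank function. Cohavi and Dobzinski [3] obtain $O(\sqrt n\log n)$ with fewer queries.
* Building on [2], Iyer, Jegelka and Bilmes [4] obtain $O(\Gamma(\sqrt n\log n,\kappa))$ for approximation and for constrained minimization. Their lower bounds match up to logarithmic factors.
* Svitkina and Fleischer [5] show that polynomially many queries cannot give ratio $o(\sqrt{n/\log n})$ for either problem.

The order $\sqrt{n/\log n}$ had been attained for particular problems, including sparsest cut and uniform load balancing [5] and linear ordering [6]. For a cardinality lower bound, [5] attains it with a randomized bicriteria algorithm that may return only half the required number of elements.

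### 1.2 New results

For $A\subseteq V$, submodularity gives the Nemhauser–Wolsey–Fisher bound [7]
$$f(S)\le U_A(S):=f(A)+\sum_{i\in S}f(i\mid A).\tag{1}$$
Let $L$ be an integer with $2\le L\le n$. The choice $L=\lceil\log_2n\rceil$ makes all the algorithms below run in polynomial time.

**Theorem 1.** Let $1\le\beta\le n$. A deterministic algorithm running in time $2^{O(L)}\mathrm{poly}(n)$ outputs a list $\mathcal A$ of sets such that, for every $S\subseteq V$,
$$\min_{A\in\mathcal A}\Big(f(A)+\beta\sum_{i\in S}f(i\mid A)\Big)\le43\sqrt{\beta n/L}\;f(S).$$
In particular, $\hat f=\min_{A\in\mathcal A}U_A$ gives an $O(\sqrt{n/\log n})$-approximation everywhere in deterministic polynomial time.

By [5], this order is optimal. The upper bound is new even for matroid rank functions.

For smaller sets one can do better. For $1\le s\le n$ put
$$\bar s=\min\{s,\sqrt{nL}\},\qquad \xi=2+\ln\frac{nL}{\bar s^2},\qquad \rho(n,s,L)=1+\frac{\bar s\,\xi}{L}.\tag{2}$$
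The function $\rho$ is nondecreasing in $s$ and in $n$, and is at most $1+2\sqrt{n/L}$.

**Theorem 2.** A randomized algorithm running in time $2^{O(L)}\mathrm{poly}(n)$ outputs a list $\mathcal A$ such that, with probability at least $1-2^{-n}$, every nonempty $S$ satisfies
$$\min_{A\in\mathcal A}U_A(S)\le28\,\rho(n,|S|,L)\,f(S).$$

**Theorem 3.** Let $1\le\beta\le n$. In time $2^{O(L)}\mathrm{poly}(n)$ one can find $X\in\mathcal C$ with
$$f(X)\le\Big(\frac\kappa\alpha+\frac{1-\kappa}\beta\Big)^{-1}f(X^*)$$
in either of the following ways:

(a) deterministically, with $\alpha=\min\{\beta|X^*|,\lceil43\sqrt{\beta n/L}\,\rceil\}$;

(b) for $\beta=1$, with probability at least $1-2^{-n}$, with $\alpha=\min\{|X^*|,\lceil28\rho(n,|X^*|,L)\rceil\}$.

For $\beta=1$ the ratio is $\Gamma(\alpha,\kappa)$. So Theorem 3 is never worse than [1], and it replaces $\sqrt n\log n$ in [4] by $\sqrt{n/\log n}$. The gain over [4] is a factor $\log^{3/2}n$ at $\kappa=1$. For fixed $\kappa<1$, the worst-case bounds are all of order $1/(1-\kappa)$.

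As an example, consider spanning trees or perfect matchings in a graph with $v$ vertices. Part (b) gives ratio $O(v\log\log v/\log v)$ in polynomial time, compared with $O(v)$ in [4, 8].

**Theorem 4.** Let $L\ge\ln n$, $1\le s\le n$ and $\kappa\in[0,1]$. For every randomized algorithm making at most $e^L$ value queries, there is an instance with curvature at most $\kappa$ and $\mathcal C=\{X:|X|=r\}$, for some $r\le s$, on which its ratio is at least
$$\Gamma\big(\max\{1,\rho(n,s,L)/37\},\kappa\big)$$
with probability at least $0.99$.

We have $\Gamma(C\alpha,\kappa)\le C\,\Gamma(\alpha,\kappa)$ for $C\ge1$. Also, multiplying $L$ by a constant changes $\rho$ by at most a constant factor. Hence Theorem 3(b) is optimal up to a constant factor, simultaneously in $n$, $\kappa$, the bound $s$ on $|X^*|$, and $L\ge\ln n$.

Unlike the approximation of [2], our $\hat f$ need not be submodular. The polynomial in the deterministic running time has a very large degree.

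### 1.3 Method and credit

The bound that MMin-I minimizes when started at $A$ lies between $f$ and $U_A$. The analysis in [1] uses $A=\emptyset$. We construct a short list of starting points, one of which is good for any given $S$.

One submodular minimization reduces the problem to small $S$. We then grow $A$ by sampling, one scale of marginal values at a time. If many elements of $S$ have marginal value at the current scale, a sample may hit one of them, which decreases $f(S\mid A)$. The logarithmic costs of obtaining all the needed hits form a convergent series over the scales. Section 4 removes the randomness.

Several ingredients are borrowed.

* The use of overlap events of inverse polynomial probability comes from [5].
* The first reduction uses a member of the principal partition of $f$ (see [9]).
* The alternative "hit a new element, or few remain" resembles Clarkson's sampling argument [10].
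* The curvature decomposition is from [4].
* Pairwise independence and greedy vector balancing are standard [11].
* Theorem 4 uses the hard functions of [2, 4, 5] with different parameters.

The only nontrivial result used as a black box is that a submodular function can be minimized over $2^V$ in deterministic polynomial time [12].

## 2. Good sets

In Sections 2–4, fix integers $1\le s\le n$ and $a\ge1$, and a power of two $k\ge2$. Call $S$ *light* if $f(S)\le1$ and $|S|\le s$.

For a light $S$ and $q\in\{1,2,4,\dots,k\}$, define
$$H_q(A)=\sum_{i\in S:\ f(i\mid A)>1/q}f(i\mid A),\qquad \Phi(A)=f(A)+2a\,f(S\mid A).$$
The function $H_q$ is nonincreasing in $A$. Say that $A$ is *$q$-good for $S$* if
$$H_q(A)\le\frac{sq}{k^2}\qquad\text{and}\qquad\Phi(A)\le a\Big(4+\frac qk-\frac2q\Big).$$

The empty set is $1$-good, since $H_1(\emptyset)=0$ and $\Phi(\emptyset)\le2a$. Our aim is a $k$-good set, because such a set satisfies
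$$f(A)\le5a,\qquad \sum_{i\in S}f(i\mid A)\le H_k(A)+\frac{|S|}k\le\frac{2s}k.\tag{3}$$

**Lemma 5.** Let $q<k$ and $J=k/q$, and let $A$ be $q$-good for a light set $S$.

(a) Suppose that $|Z|\le a$, that $f(i\mid A)\le1/q$ for all $i\in Z$, and that some $i_0\in Z\cap S$ has $f(i_0\mid A)>1/(2q)$. Then $A\cup Z$ is $q$-good, and
$$f(S\mid A\cup Z)<f(S\mid A)-\frac1{2q}.$$

(b) Suppose that $A'\supseteq A$ and $f(A')\le f(A)+a(1/q+1/J)$. Suppose also that at most $s/J^2$ elements $i\in S$ satisfy both $f(i\mid A)\le1/q$ and $f(i\mid A')>1/(2q)$. Then $A'$ is $2q$-good.

*Proof.* (a) Since $i_0\in S\cap Z$,
$$f(S\mid A\cup Z)\le f(S\mid A\cup\{i_0\})=f(S\mid A)-f(i_0\mid A).$$
Also $f(A\cup Z)\le f(A)+a/q$. So $\Phi$ does not increase, and neither does $H_q$.

(b) An element counted in $H_{2q}(A')$ is either counted in $H_q(A)$, or is one of the at most $s/J^2$ exceptional elements. Each exceptional element contributes at most $1/q$. Therefore
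$$H_{2q}(A')\le\frac{sq}{k^2}+\frac{s}{J^2q}=\frac{2sq}{k^2}.$$
Moreover,
$$\Phi(A')\le\Phi(A)+a\Big(\frac1q+\frac qk\Big)\le a\Big(4+\frac{2q}k-\frac2{2q}\Big).\qquad\square$$

## 3. Finding good sets by sampling

**Proposition 6.** Let $\theta=\min\{1,as/n\}$. In time $\mathrm{poly}(n,k,a)$ one can sample a set $A$ such that, for each light $S$,
$$\Pr[A\text{ is $k$-good for }S]\ge(\theta/64)^{2k}.$$

*Proof.* Start with $A=\emptyset$. For $q=1,2,4,\dots,k/2$, run a phase of $2q$ rounds. In each round, do nothing with probability $1/2$. Otherwise, draw $a$ independent uniform elements of $V$ and add to $A$ those with $f(i\mid A)\le1/q$. Marginals are evaluated at the start of the round.

Fix a light $S$, and suppose that $A$ is $q$-good at the start of phase $q$. Put $J=k/q$. Call a round *successful* in either of these cases:

* $A$ is $2q$-good and the round does nothing;
* $A$ is not $2q$-good and the round draws an element of
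$$T=\{i\in S:\ 1/(2q)<f(i\mid A)\le1/q\}.$$

By Lemma 5(a), a success of the second kind keeps $A$ $q$-good and lowers $f(S\mid A)$ by more than $1/(2q)$. Since $0\le f(S\mid A)\le1$, this cannot happen $2q$ times. So if all rounds of the phase succeed, it ends with a $2q$-good set.

If $A$ is $q$-good but not $2q$-good, then Lemma 5(b) with $A'=A$ gives $|T|>s/J^2$. Hence, given that all earlier rounds succeeded, each round succeeds with probability at least
$$\tfrac12\big(1-e^{-as/(nJ^2)}\big)\ge\frac\theta{4J^2}.$$
Write $J=2^j$, so that $q=k2^{-j}$. Using $\sum_{j\ge1}2^{-j}=1$ and $\sum_{j\ge1}j2^{-j}=2$, all rounds succeed with probability at least
$$\prod_{j\ge1}\Big(\frac\theta{4\cdot4^j}\Big)^{2k2^{-j}}=(\theta/4)^{2k}\,4^{-4k}=(\theta/64)^{2k}.\qquad\square$$

## 4. Finding good sets deterministically

**Proposition 7.** For a suitable integer $1\le a\le2n/s$, a deterministic algorithm running in time $2^{O(k)}\mathrm{poly}(n)$ outputs a list that contains a $k$-good set for every light $S$.

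There are exponentially many light sets, so we cannot track them individually. We instead bound the fraction of good outputs from below by a polynomial of constant degree in an encoding of $S$. We then control the coefficients of that polynomial.

Composing procedures will double the degree, so only a constant number of layers of composition is affordable. Seven layers suffice, because each basic procedure collects many hits at once.

### 4.1 Blocks and the encoding of $S$

Identify $V$ with a subset of a field $\mathbb F$ whose order $n'$ is a power of two with $2n\le n'<4n$. Put $a=\lfloor n'/(2s)\rfloor$. Then $1\le a\le2n/s$, and $\pi:=a/n'$ lies in $[1/(4s),1/(2s)]$.

Fix $E\subseteq\mathbb F$ with $|E|=a$. For $\omega=(\omega',\omega'')\in\mathbb F^2$, define the *block*
$$Y_\omega=\{i\in V:\ \omega'i+\omega''\in E\}$$
if $\omega'\ne0$, and $Y_\omega=\emptyset$ otherwise. Then $|Y_\omega|\le a$.

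Let $\omega$ be uniform. Conditioned on $\omega'\ne0$, each element lies in $Y_\omega$ with probability $\pi$, and each pair with probability at most $\pi^2$. Thus, for light $S$ and $i\in S$,
$$\Pr[Y_\omega\cap S=\{i\}]\ge\tfrac12(\pi-s\pi^2)\ge\frac1{16s}.\tag{4}$$

Introduce $D=n(n')^2$ formal variables $y_{\omega,i}$, for $\omega\in\mathbb F^2$ and $i\in V$. For a polynomial $P$ in these variables with rational coefficients, let $P(S)$ be its value at the $0/1$ point
$$y_{\omega,i}=\mathbf 1[Y_\omega\cap S=\{i\}].$$
Norms and inner products of polynomials refer to their coefficient vectors. We have $|P(S)|\le\|P\|_1$ and $\|P^2\|_1\le\|P\|_1^2$.

### 4.2 Certified procedures

A *procedure* takes a set $A$ as input and runs for a fixed number of steps. It outputs a list of sets, with repetitions allowed, of a fixed length $2^\ell$. In each step it reads a fresh uniform seed of $\sigma$ bits. It is otherwise deterministic, and it does not know $S$.

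In step $r$ it also computes a polynomial $\Delta_r$ of degree at most $c$, determined by $A$ and the first $r$ seeds. We require a number $K$ and fixed weights $w_r>0$, with $\sum_rw_r\le1$, such that the following hold for every input.

* **(P1)** For any values of the earlier seeds, the average of $\Delta_r$ over the $r$-th seed is the zero polynomial.
* **(P2)** For all seeds, $\|\Delta_r\|_1\le Kw_r$, and $|\Delta_r(S)|\le w_r$ for every light $S$.

A *condition* $\mathcal P$ assigns a family of sets $\mathcal P(S)$ to each light $S$. The procedure *certifies $\mathcal P\to\mathcal Q$ with margin $2^{-m}$*, where $m\ge1$ is an integer, if the following also holds.

* **(P3)** For every light $S$, every input $A\in\mathcal P(S)$, and **every** choice of seeds, the fraction of output entries that lie in $\mathcal Q(S)$ is at least
$$2^{-m}+\sum_r\Delta_r(S).$$

**Lemma 8 (composition).** For $i=1,\dots,N$, let $\Pi_i$ certify $\mathcal P_{i-1}\to\mathcal P_i$ with margin $2^{-m_i}$ and list length $2^{\ell_i}$. Let $c,K,\sigma$ be common upper bounds on their other parameters. Then there is a procedure certifying $\mathcal P_0\to\mathcal P_N$ with
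$$m'\le6\sum_im_i,\qquad \ell'\le\sum_i\ell_i+6\sum_i\sum_{l\le i}m_l,$$
$$c'=2c,\qquad K'=2K^2,\qquad\sigma'=2\max\{\sigma,m'\}.$$
Its number of operations is at most $2^{O(\ell'+\sigma')}(D+1)^{O(c)}$ times the total for $\Pi_1,\dots,\Pi_N$.

*Proof.* Put
$$\mu_i=2^{-m_i},\qquad\nu_0=1,\qquad\nu_i=\nu_{i-1}\mu_i/2,\qquad d_i=\nu_i^{-3},$$
and define $m'$ by $2^{-m'}=\nu_N^3$.

*Construction.* Start with the list $\mathcal L_0=(A)$. In stage $i$, run $d_i$ copies of $\Pi_i$ on each entry of $\mathcal L_{i-1}$, and concatenate all outputs to form $\mathcal L_i$. Output $\mathcal L_N$. Since $\log_2d_i=3\sum_{l\le i}(m_l+1)$, the bounds on $m'$ and $\ell'$ follow.

All copies in a stage run in lockstep. Their common $r$-th step is step $(i,r)$ of the new procedure. Its seed specifies a uniform affine function on the field of order $2^{\sigma'/2}\ge d_i$. Evaluating this function at $d_i$ distinct points and truncating gives $d_i$ pairwise independent uniform seeds. On every entry, the $j$-th copy uses the $j$-th of these seeds.

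*The polynomials.* Let $w_{i,r}$ be the weights of $\Pi_i$. For an entry $x$ of $\mathcal L_{i-1}$, let $Q_{x,r}$ be the average of the step-$r$ polynomials of its $d_i$ copies. Define
$$\Psi_{i,r}=\frac1{|\mathcal L_{i-1}|}\sum_{x\in\mathcal L_{i-1}}\frac{Q_{x,r}^2}{w_{i,r}}.$$
Let $\bar\Psi_{i,r}$ be its average over the current seed, with the earlier seeds fixed. We compute this average by trying every value of the current seed, which gives the stated operation count.

Fix a light $S$. Given the earlier seeds, $Q_{x,r}(S)$ is an average of $d_i$ pairwise independent variables, each of mean zero and absolute value at most $w_{i,r}$. Together with (P2), this gives
$$0\le\Psi_{i,r}(S)\le w_{i,r},\qquad0\le\bar\Psi_{i,r}(S)\le\frac{w_{i,r}}{d_i},\qquad\|\Psi_{i,r}\|_1\le K^2w_{i,r}.\tag{5}$$
Set
$$\Delta'_{i,r}=\frac{\nu_N^2}{4\nu_i^2}\,(\bar\Psi_{i,r}-\Psi_{i,r}),\qquad w'_{i,r}=\frac{\nu_N^2}{4\nu_i^2}\,w_{i,r}.$$
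The new weights sum to at most $\frac14\sum_{j\ge0}4^{-j}<1$. Property (P1) holds by definition, and (P2) follows from (5).

*Property (P3).* Suppose $A\in\mathcal P_0(S)$, and fix all seeds. Let $G_i$ be the fraction of $\mathcal L_i$ that lies in $\mathcal P_i(S)$, so $G_0=1$.

For an entry $x$ of $\mathcal L_{i-1}$, put $z_x=\sum_rQ_{x,r}(S)$. If $x\in\mathcal P_{i-1}(S)$, then by (P3) for $\Pi_i$, the fraction of the sets produced from $x$ that lie in $\mathcal P_i(S)$ is at least
$$\mu_i+z_x\ge\frac{\mu_i}2-\frac{z_x^2}{2\mu_i}.$$
For any other entry, the fraction is at least $0\ge-z_x^2/(2\mu_i)$.

By Cauchy–Schwarz, $z_x^2\le\sum_rQ_{x,r}(S)^2/w_{i,r}$. Every entry produces the same number of sets, so averaging over $x$ gives
$$G_i\ge\frac{\mu_i}2G_{i-1}-\frac1{2\mu_i}\sum_r\Psi_{i,r}(S).$$
Divide by $\nu_i$, use $\mu_i\ge2\nu_i$, and sum over $i$:
$$\frac{G_N}{\nu_N}\ge1-\sum_i\frac1{4\nu_i^2}\sum_r\Psi_{i,r}(S).$$
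By (5),
$$\sum_i\frac1{4\nu_i^2}\sum_r\bar\Psi_{i,r}(S)\le\sum_i\frac{\nu_i}4\le\frac14.$$
Therefore
$$G_N\ge\nu_N^2\cdot\frac{G_N}{\nu_N}\ge\frac34\nu_N^2+\sum_{i,r}\Delta'_{i,r}(S)\ge2^{-m'}+\sum_{i,r}\Delta'_{i,r}(S).\qquad\square$$

### 4.3 The basic procedure

Fix $q\in\{1,2,4,\dots,k/2\}$ and put
$$J=\frac kq,\qquad\delta=\frac1{16J^2},\qquad R=\max\Big\{1,\frac qJ\Big\},\qquad u=\Big\lceil\frac{\delta R}2\Big\rceil.$$
Then
$$\frac q{32J^3}\le u\le R\le q.\tag{6}$$
For an integer $p\ge0$, let $\mathcal G_p(S)$ consist of

* all $2q$-good sets, and
* all $q$-good sets $A$ with $f(S\mid A)\le1-pu/(2q)$.

**Lemma 9.** There is a procedure that certifies $\mathcal G_p\to\mathcal G_{p+1}$ for every $p\ge0$, with
$$\ell\le m=O(u\log J),\qquad c=1,\qquad K=n,\qquad\sigma=O(\log n).$$
It runs in time $2^{\ell}\,\mathrm{poly}(n,k)$.

*Proof.* Let $A_0=A$. In step $r=1,\dots,R$, read a seed $\omega_r\in\mathbb F^2$ and set
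$$W_r=\{i\in V:\ f(i\mid A)\le1/q,\ \ f(i\mid A_{r-1})>1/(2q)\},$$
$$Z_r=Y_{\omega_r}\cap W_r,\qquad A_r=A_{r-1}\cup Z_r.$$
Output $A$, $A_R$, and the set $A\cup\bigcup_{r\in I}Z_r$ for every $I\subseteq\{1,\dots,R\}$ with $|I|=u$. Pad the list to the next power of two, $2^\ell$. Since $\binom Ru\le(2e/\delta)^u$, we have $\ell=O(u\log J)$.

Let $h_r=\sum_{i\in W_r}y_{\omega_r,i}$, and let $\bar h_r$ be its average over $\omega_r$. For light $S$ we have $h_r(S)\in\{0,1\}$, and $h_r(S)=1$ implies $Z_r\cap S\ne\emptyset$. The set $W_r$ does not depend on $\omega_r$, so (4) gives
$$\bar h_r(S)\ge\frac{|W_r\cap S|}{16s}.$$
Put $z=\frac1R\sum_r\big(h_r(S)-\bar h_r(S)\big)$, so that $z\le1$.

*Claim.* If $A\in\mathcal G_p(S)$ and $z\ge-\delta/2$, then some output lies in $\mathcal G_{p+1}(S)$.

If $A$ is $2q$-good, the output $A$ works. Otherwise $A$ is $q$-good with $f(S\mid A)\le1-pu/(2q)$, and there are two cases.

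*Case 1: $|W_r\cap S|\le s/J^2$ for some $r$.* Every $i$ with $f(i\mid A)\le1/q$ and $f(i\mid A_R)>1/(2q)$ lies in $W_r$. Also
$$f(A_R)-f(A)\le Ra/q\le a(1/q+1/J).$$
By Lemma 5(b), $A_R$ is $2q$-good.

*Case 2: $|W_r\cap S|>s/J^2$ for all $r$.* Then $\bar h_r(S)\ge\delta$ for all $r$, so $\sum_rh_r(S)\ge\delta R/2$. Hence there is a set $I$ of $u$ indices with $Z_r\cap S\ne\emptyset$ for each $r\in I$.

Add the sets $Z_r$, $r\in I$, to $A$ in increasing order of $r$. Just before $Z_r$ is added, the current set lies between $A$ and $A_{r-1}$. So every element of $Z_r$ has current marginal value in $(1/(2q),1/q]$. Lemma 5(a) therefore applies $u$ times, and the resulting output lies in $\mathcal G_{p+1}(S)$. This proves the claim.

By the claim, for $A\in\mathcal G_p(S)$ the fraction of outputs in $\mathcal G_{p+1}(S)$ is at least
$$2^{-\ell}\,\mathbf 1[z\ge-\delta/2]\ge2^{-\ell-1}(z+\delta/2).$$
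Thus (P1)–(P3) hold with
$$\Delta_r=\frac{2^{-\ell-1}}R(h_r-\bar h_r),\qquad w_r=\frac1R,\qquad2^{-m}=2^{-\ell-2}\delta.\qquad\square$$

### 4.4 Proof of Proposition 7

**One phase.** Fix $q$, and let $b$ be the least positive integer with $b^6u>2q$. By (6), $b\ge2$, so $b\le2(b-1)$. Minimality of $b$ and (6) then give
$$b^6u\le128q,\qquad b\le4\sqrt J.$$

Let $\Pi^{(0)}$ be the procedure of Lemma 9. Let $\Pi^{(t+1)}$ be the composition, by Lemma 8, of $b$ instances of $\Pi^{(t)}$. Then $\Pi^{(t)}$ certifies $\mathcal G_p\to\mathcal G_{p+b^t}$ for every $p$, and its parameters satisfy
$$m^{(t+1)}\le6b\,m^{(t)},\qquad\ell^{(t+1)}\le b\,\ell^{(t)}+6b^2m^{(t)}.$$
Consequently,
$$m^{(6)}=O(b^6u\log J)=O(q\log J),$$
$$\ell^{(6)}=O(b^7u\log J)=O(q\sqrt J\log J).$$

Every $q$-good set lies in $\mathcal G_0(S)$. Since $b^6u>2q$, the family $\mathcal G_{b^6}(S)$ contains only $2q$-good sets. So $\Pi^{(6)}$ certifies "$q$-good $\to$ $2q$-good".

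**All phases.** Apply Lemma 8 once more, to the procedures for $q=1,2,4,\dots,k/2$ in this order.

The phase with $J=2^j$ has margin exponent $O(kj2^{-j})$ and length exponent $O(kj2^{-j/2})$. It is followed by $j-1$ phases, so it occurs $j$ times in the double sum of Lemma 8. We obtain a procedure $\Pi$ certifying "$1$-good $\to$ $k$-good" with
$$m=O\Big(k\sum_{j\ge1}j2^{-j}\Big)=O(k),$$
$$\ell=O\Big(k\sum_{j\ge1}\big(j2^{-j/2}+j^22^{-j}\big)\Big)=O(k).$$

There are seven layers of composition. Hence $c=128$, $K=\mathrm{poly}(n)$ and $\sigma=O(k+\log n)$, and $\Pi$ uses $2^{O(k)}\mathrm{poly}(n)$ operations.

All weights, margins and list lengths are powers of two, so all coefficients are dyadic rationals. Each layer multiplies their bit length by a constant and adds $O(k+\log n)$. Their bit length is therefore $O(k+\log n)$.

**Choosing the seeds.** Run $\Pi$ on input $\emptyset$ a total of
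$$M=4^{m+1}K^2(D+1)^c$$
times, one run after another. Maintain the sum $\Sigma$ of all polynomials $\Delta_r$ of $\Pi$ from the steps taken so far, over all runs. In each step, try all seeds and choose one with $\langle\Sigma,\Delta_r\rangle\le0$. Such a seed exists by (P1).

The step increases $\|\Sigma\|_2^2$ by at most $\|\Delta_r\|_2^2\le K^2w_r^2$. So at the end $\|\Sigma\|_2^2\le MK^2$. There are at most $(D+1)^c$ monomials, and hence every light $S$ satisfies
$$|\Sigma(S)|\le\|\Sigma\|_1\le(D+1)^{c/2}K\sqrt M=\tfrac12M2^{-m}.$$

The empty set is $1$-good for every light $S$. By (P3), the fractions of $k$-good outputs in the $M$ runs sum to at least $M2^{-m}+\Sigma(S)>0$. So the concatenation of the $M$ lists contains a $k$-good set for $S$. The total time is $2^{O(k)}\mathrm{poly}(n)$. $\square$

## 5. Proofs of Theorems 1–3

We always put $\emptyset$ in $\mathcal A$. It satisfies
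$$U_\emptyset(S)\le|S|\,f(S),\tag{7}$$
which in particular handles all sets with $f(S)=0$.

Call the numbers $2^jf(i)$, for $f(i)>0$ and $0\le j\le\lceil\log_2n\rceil$, the *scales*. We have $\max_{i\in S}f(i)\le f(S)\le n\max_{i\in S}f(i)$. So every $S$ with $f(S)>0$ has a scale $t$ with
$$f(S)\le t\le2f(S).\tag{8}$$

### Proof of Theorem 1

Let $k$ be the largest power of two not exceeding $L$, and let $s=\lceil\sqrt{nk/\beta}\,\rceil$. Then $1\le s\le n$ and $s\le2\sqrt{nk/\beta}$.

For each scale $t$, do the following with $f_t=f/t$.

1. Compute a minimizer $B$ of the submodular function $f_t(B)-|B|/s$.
2. Apply Proposition 7 to $f_t$.
3. For each set $A$ in the resulting list, put $A\cup B$ in $\mathcal A$.

Fix $S$ and a scale $t$ satisfying (8). Comparing $B$ with $\emptyset$ gives $f_t(B)\le n/s$. Comparing $B$ with $B\cup S$ gives
$$|S\setminus B|\le s\,f_t(S\mid B)\le s.$$
So $S\setminus B$ is light for $f_t$, and the list contains a set $A$ that is $k$-good for it. By (3) and $a\le2n/s$,
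$$\begin{aligned}
f_t(A\cup B)+\beta\sum_{i\in S}f_t(i\mid A\cup B)
&\le f_t(A)+f_t(B)+\beta\sum_{i\in S\setminus B}f_t(i\mid A)\\
&\le\frac{11n}s+\frac{2\beta s}k\le15\sqrt{\beta n/k}.
\end{aligned}$$
Multiply by $t\le2f(S)$, and use $k\ge L/2$ and $30\sqrt2<43$. The last assertion of the theorem follows from (1), with $\beta=1$ and $L=\lceil\log_2n\rceil$. $\square$

*Remark.* A randomized version of Theorem 1 does not need Section 4. Use Proposition 6 with $a=\lceil n/s\rceil$. For a fixed $S$ and the correct scale, each trial succeeds with probability at least $2^{-12k}$.

### Proof of Theorem 2

Include the list of Theorem 1 with $\beta=1$. It handles all $S$ with $|S|\ge\sqrt{nL}$, for which $\rho=1+2\sqrt{n/L}$.

Now consider each positive integer $s<\sqrt{nL}$, with $\xi$ as in (2). If $L<2\xi$, then $s\le2\rho(n,s,L)$, and (7) handles all sets of size $s$.

Otherwise, let $k\ge2$ be the largest power of two not exceeding $L/\xi$, and let $a=\lceil s/k\rceil$. In Proposition 6 we then have $\theta\ge s^2/(nL)=e^{2-\xi}$. Since $\xi\ge2$,
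$$(\theta/64)^{2k}\ge e^{-6k\xi}\ge e^{-6L}.$$
For each scale $t$, draw $\lceil2ne^{6L}\rceil$ independent samples from Proposition 6 applied to $f/t$, and put them in $\mathcal A$.

Fix $S$ with $|S|=s$ and a scale satisfying (8). Except with probability at most $e^{-2n}$, some sample $A$ is $k$-good for $S$. By (3) and $k\ge L/(2\xi)$,
$$U_A(S)\le2\Big(5a+\frac{2s}k\Big)f(S)\le\Big(10+\frac{28s\xi}L\Big)f(S)\le28\,\rho(n,s,L)\,f(S).$$
A union bound over the at most $2^n$ sets completes the proof. $\square$

### Proof of Theorem 3

We try all $n$ possible values of $|X^*|$ and return the best set found. So we may assume that $\alpha$ is known.

**Case $\alpha\ge\beta$.** Following [4], write $f=g+\lambda$, where
$$\lambda(X)=(1-\kappa)\sum_{i\in X}f(i).$$
By the definition of $\kappa$, the function $g$ is monotone and submodular, with $g(\emptyset)=0$. By subadditivity, $\lambda(X)\ge(1-\kappa)f(X)$.

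Apply Theorem 1 to $g$ for part (a), and Theorem 2 for part (b). Together with (7), this gives a list that contains a set $A$ with
$$g(A)+\beta\sum_{i\in X^*}g(i\mid A)\le\alpha\,g(X^*).\tag{9}$$
In part (b), this holds with probability at least $1-2^{-n}$.

Put $\eta=\beta/\alpha\le1$. For every $A$ in the list, call the linear oracle with the nonnegative weights
$$\gamma_i=\eta\,g(i\mid A)+\lambda(i).$$
Let $X$ be its answer for a set $A$ satisfying (9). By (1), the oracle guarantee, and (9),
$$\eta g(X)+\lambda(X)\le\eta g(A)+\gamma(X)\le\eta g(A)+\beta\gamma(X^*)\le\beta f(X^*).$$
On the other hand,
$$\eta g(X)+\lambda(X)=\eta f(X)+(1-\eta)\lambda(X)\ge(\eta\kappa+1-\kappa)f(X).$$
Combining these and dividing by $\beta$ gives the claimed ratio.

**Case $\alpha<\beta$.** Apply Theorem 1 to $f$ itself, so that (9) holds with $f$ in place of $g$. Call the oracle with the weights $f(i\mid A)$. By (1), its answer satisfies $f(X)\le\alpha f(X^*)$. This suffices, because $\alpha\le(\kappa/\alpha+(1-\kappa)/\beta)^{-1}$. $\square$

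## 6. Proof of Theorem 4

Let $\bar s,\xi,\rho$ be as in (2). We may assume $\rho>37$, since otherwise the asserted ratio is $1$. Put
$$r=\lfloor\bar s\rfloor,\qquad p=\lceil15L/\xi\rceil.$$
Since $\xi\le2+2\ln n\le3L$, we have $p\le18L/\xi$. Also $r\ge\bar s/2$. Hence
$$\frac rp\ge\frac{\bar s\xi}{36L}=\frac{\rho-1}{36}\ge\frac\rho{37}>1.$$

Let $T$ be a uniformly random $r$-subset of $V$, and define
$$\phi(X)=\min\{|X|,r\},\qquad\phi_T(X)=\min\{|X|,\ r,\ p+|X\setminus T|\}.$$
Both are matroid rank functions; the second belongs to a truncated partition matroid. So
$$f_0=\kappa\phi+(1-\kappa)|\cdot|,\qquad f_T=\kappa\phi_T+(1-\kappa)|\cdot|$$
are monotone and submodular, with curvature at most $\kappa$.

Fix a set $X$, and choose $X'\subseteq X$ with $|X'|=\min\{|X|,r\}$. If $|X'\cap T|\le p$, then
$$\phi(X)\ge\phi_T(X)\ge\phi_T(X')=|X'|=\phi(X).$$
Using $r^2/n\le Le^{2-\xi}$, we obtain
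$$\Pr[f_T(X)\ne f_0(X)]\le\binom rp\Big(\frac rn\Big)^p\le\Big(\frac{er^2}{np}\Big)^p\le\Big(\frac{\xi e^{3-\xi}}{15}\Big)^p\le e^{-p\xi/2}\le e^{-7L}.$$
The fourth inequality uses $\xi e^{-\xi/2}\le2/e$ and $2e^2<15$.

Fix the algorithm's random bits, and run it on $f_0$ with $\mathcal C=\{X:|X|=r\}$. Its queries and its output do not depend on $T$. With probability at least $1-(e^L+1)e^{-7L}>0.99$ over $T$, the functions $f_T$ and $f_0$ agree on all these sets.

In that event, the algorithm returns the same set when run on $f_T$, and this set has value $r$. But $T$ is feasible and $f_T(T)=\kappa p+(1-\kappa)r$. The ratio is therefore at least
$$\frac r{\kappa p+(1-\kappa)r}=\Gamma(r/p,\kappa)\ge\Gamma(\rho/37,\kappa).$$
By averaging, there is a fixed $T$ for which this happens with probability at least $0.99$ over the algorithm's random bits. $\square$
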